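\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem*{Main}{Main Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Fat minors and almost additive tree covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a geodesic metric space with no $K$-fat $H$ minor is
approximated by boundedly many trees.  For every $\eps>0$ it admits $n$
non-contracting maps to trees such that each distance is realized by one of
them, up to a factor $1+\eps$ and an additive error $CK$.  Here $H$ is an
arbitrary finite graph, $C$ depends only on $H$, and $n$ depends only on $H$
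and $\eps$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{tree} is a simplicial tree, possibly infinite, whose
edges have positive lengths.  A \emph{tree cover} of size $n$ of a metric
space $X$ is a family of $n$ maps $f_i:X\to T_i$ to trees, none of which
decreases any distance.  It has \emph{distortion} $(\alpha,\beta)$ if
\[
        \min_i d_{T_i}\bigl(f_i(x),f_i(y)\bigr)\leq\alpha\,d(x,y)+\beta
        \qquad(x,y\in X).
\]

Fat minors (Definition~\ref{D:fat}) are the large-scale analogues of graph
minors.  Excluding a small fat minor determines a metric with surprising
precision.  A geodesic space with no fat triangle differs from a tree by a
bounded additive error \cite{CDNRV,Kerr,GP}.  Papasoglu--Swenson \cite{PS}
proved that a space with no fat theta curve differs from a cactus by a
bounded additive error.  Georgakopoulos--Papasoglu \cite{GP} asked for which
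graphs $H$ a statement of this kind holds; see \cite{NSS2,CV} for related
results.

For general $H$ there is no single minor-excluded model, even if a
multiplicative error is allowed.  The fat minor conjecture of \cite{GP} was
disproved in \cite{DHIM}.  Albrechtsen--Davies \cite{AD} then found graphs
which exclude a fixed grid as a fat minor and are not uniformly
quasi-isometric to the members of any proper minor-closed class.  We show
that almost additive precision is nevertheless available for every $H$, if
the single model is replaced by finitely many trees.

Tree covers of bounded size and distortion $(1+\eps,0)$ exist for Euclidean
spaces \cite{ADMSS} and for doubling spaces \cite{BFN}.
Chang--Conroy--Le--Milenkovi\'c--Solomon--Than constructed them for planar
graphs \cite{CC1} and then for graphs with an excluded minor \cite{CC2}.
Less is known when only a fat minor is excluded.  Such graphs have separators
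covered by few balls \cite{BLPP} and satisfy a metric form of flatness
\cite{FLMPP}.  Hickingbotham--Illingworth--Micek--Walczak \cite{HIMW} recently
proved that they have finite Assouad--Nagata dimension.  By the method of
\cite{BFN} this yields tree covers with some multiplicative constant depending
on $H$.  Our theorem brings this constant arbitrarily close to one, with an
additive error which does not depend on $\eps$.

\begin{Main}
For every finite graph $H$ and every $\eps>0$ there are constants $C=C(H)$ and
$n=n(H,\eps)$ with the following property.  If a geodesic metric space
contains no $K$-fat $H$ minor, for some $K>0$, then it has a tree cover of
size $n$ and distortion $(1+\eps,CK)$.
\end{Main}

\begin{Cor}\label{C:induced}
For every finite graph $H$ and every $\eps>0$, each connected graph with no
induced $H$ minor has a tree cover of size $n(H,\eps)$ and distortion
$(1+\eps,4C(H))$.
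\end{Cor}

\begin{proof}
Suppose that the graph contains a $4$-fat $H$ minor.  Enlarge its branch sets
and branch paths to subgraphs.  Those which were required to be far apart
remain disjoint and non-adjacent, so they give an induced $H$ minor.  Hence
the Main Theorem applies with $K=4$.
\end{proof}

Corollary~\ref{C:induced} covers, for example, all string graphs.  By the
usual lowest common ancestor data structure, it gives distance oracles of
linear size and constant query time with distortion $(1+\eps,O(1))$ in every
class which excludes an induced minor.  The Main Theorem also contains the
existence statement of \cite{CC2}, since a weighted graph with no $K_t$ minor,
$t\geq4$, has no $K$-fat $K_t$ minor for any $K>0$.  One cannot take $\eps=0$,
even for the Euclidean plane (Remark~\ref{R:sharp}).  Our bound on $n$ comes
from Ramsey's theorem and is very large.

The proof has three steps.  The main one is Theorem~\ref{T:colouring}, which
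bounds the dimension of \emph{every subset} of the space, with diameters
measured along paths that stay within a fixed distance of that subset.  This
does not follow formally from \cite{HIMW}, because deleting vertices can
create fat minors.  We prove it by repeated layering, as in
Klein--Plotkin--Rao \cite{KPR}.  This produces a tower of connected sets, each
resting on the previous one.  We show that the top of a tall tower is
tree-like.  Otherwise it carries a haven, and the floors of the tower can be
used to lead the edges of a fat minor past one another.

In the second step we alternately localize and delete small balls, following
the strategy of Grohe--Kreutzer--Siebertz \cite{GKS} for the splitter game.
A Ramsey argument, in the spirit of \cite{FLMPP}, shows that this process
stops.  It provides a bounded system of hubs for all paths of a given length
(Theorem~\ref{T:hubs}).  Finally we assemble the hubs of different scales into
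trees, in the manner of \cite{BFN,CC1}.

\section{Fat minors}\label{S:fat}

We write $d(A,B)$ for the infimum of the distances between points of $A$ and
points of $B$, and $N_r(A)$ for the closed $r$-neighbourhood of $A$.

\begin{Def}[\cite{GP}]\label{D:fat}
Let $H$ be a finite graph and $K>0$.  A \emph{$K$-fat $H$ minor} consists of a
connected \emph{branch set} $V_u$ for each vertex $u$ of $H$, and a
\emph{branch path} joining $V_u$ to $V_v$ for each edge $uv$.  Any two of these
sets must be at distance at least $K$, unless they are a branch path and the
branch set of one of its ends.
\end{Def}

Fix $H$, and an integer $t\geq2$ such that $H$ has at most $t$ vertices and at
most $t$ edges.  Given a geodesic metric space $X_0$ and $s>0$, let $X_s$ be
the graph on the points of $X_0$ in which distinct points are adjacent if they
are at most $s$ apart.  For an integer $p$, two points are at distance at most
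$p$ in $X_s$ exactly when they are at distance at most $ps$ in $X_0$.

\begin{Lem}\label{L:graph}
If $X_0$ has no $K$-fat $H$ minor and $s\geq K$, then $X_s$ has no $3$-fat
$K_{t,t}$ minor.
\end{Lem}

\begin{proof}
Subdividing each edge of $H$ once gives a subgraph of $K_{t,t}$, so a $3$-fat
$K_{t,t}$ minor in $X_s$ contains a $3$-fat $H$ minor.  Replace each edge of
$X_s$ in the latter by a geodesic of $X_0$.  Every point of such a geodesic is
within $s/2$ of one of its ends, and vertices at distance at least $3$ in
$X_s$ are more than $2s$ apart in $X_0$.  We obtain an $s$-fat $H$ minor in
$X_0$.
\end{proof}

Until Section~\ref{S:trees}, $X$ is a connected graph, possibly infinite, with
no $3$-fat $K_{t,t}$ minor, and $d$ is its metric.  Subsets of $X$ are sets of
vertices, and are identified with the subgraphs they induce.  We write $d_A$
for the path metric of the subgraph $A$; it may take the value $\infty$.  A
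\emph{constant} is a number which depends only on $t$.  Two configurations
are excluded in $X$.

\begin{Lem}\label{L:touch}
There are no connected sets $A_1,\ldots,A_t,A'_1,\ldots,A'_t$ such that
$d(A_i,A'_j)=3$ for all $i,j$, while $d(A_i,A_j)>10$ and $d(A'_i,A'_j)>10$ for
$i\neq j$.
\end{Lem}

\begin{proof}
Join $A_i$ to $A'_j$ by a path of length $3$.  This path is more than $7$ away
from the other given sets and more than $4$ away from the other such paths.  We
obtain a $3$-fat $K_{t,t}$ minor.
\end{proof}

\begin{Lem}\label{L:ramsey}
For every $L$ there is $q=q(t,L)$ such that the following do not exist:
vertices $v_1,\ldots,v_q$, and paths $P_{ij}$ of length at most $L$ from $v_i$
to $v_j$ for all $i<j$, with
\[
        d(P_{ij},P_{i'j'})>6\qquad\text{whenever }j<i'.
\]
\end{Lem}

\begin{proof}
Write $P_{ij}(u)$ for the $u$-th vertex of $P_{ij}$.  Colour each quadruple of
indices $a<b<c<e$ as follows.  Record whether $d(P_{ac},P_{be})\leq2$ and, if
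so, record a pair $(u,u')$ with $d(P_{ac}(u),P_{be}(u'))\leq2$.  Record the same
information for $P_{ae}$ and $P_{bc}$.  The number of colours is bounded in
terms of $L$.  By Ramsey's theorem, if $q$ is large there are $2t+2t^2$ indices
all of whose quadruples have the same colour.  Renumber them $1,2,\ldots$.

If the first record contains a pair $(u,u')$, then consecutive terms of
\[
        P_{13}(u),\quad P_{26}(u'),\quad P_{15}(u),\quad P_{46}(u')
\]
are at distance at most $2$, so $d(P_{13},P_{46})\leq6$.  If the second record
contains a pair $(u,u')$, then $P_{23}(u')$ and $P_{45}(u')$ are both within $2$
of $P_{16}(u)$.  Each case contradicts the hypothesis.  So any two of our paths
with four distinct indices are at distance at least $3$.

Subdivide each edge of $K_{t,t}$ twice, and identify the $2t+2t^2$ vertices of
the resulting graph with our indices.  Each of its edges then corresponds to
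one of the paths.  Take the middle edges as branch paths, and for each
original vertex take the union of the edges at that vertex as its branch set.
This is a $3$-fat $K_{t,t}$ minor.
\end{proof}

\section{Layerings and towers}\label{S:towers}

\subsection{Intrinsic colourings}

Let $Y\subset W\subset X$.  An \emph{$r$-chain} in $Y$ is a sequence
$y_0,\ldots,y_p$ with $d_Y(y_{i-1},y_i)\leq r$ for all $i$.  A colouring of $Y$
is \emph{$(r,D)$-bounded in $W$} if $d_W(y_0,y_p)\leq D$ for every
monochromatic $r$-chain $y_0,\ldots,y_p$ in $Y$.

\begin{Thm}\label{T:colouring}
There are constants $k$, $J$ and $c$ such that, for every $Y\subset X$ and every
integer $r\geq1$, the set $Y$ has a $k$-colouring which is $(r,cr)$-bounded in
$N_J(Y)$.
\end{Thm}

The case $Y=X$ says that $X$ has finite Assouad--Nagata dimension, which is
proved with a much better value of $k$ in \cite{HIMW}.  For us it is essential
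that $Y$ is arbitrary and that $J$ depends on neither $Y$ nor $r$.

\subsection{Towers}

Put
\[
        m=t^3,\qquad I_j=10^{m+3-j}\quad(1\leq j\leq m+1),\qquad
        J=3I_1+10t.
\]
Thus $I_j=10I_{j+1}$ and $I_{m+1}=100$.

\begin{Def}\label{D:rests}
A set $A$ \emph{rests on} a set $E$ at \emph{height} $h$ with \emph{reach} $w$
if $d(A,E)\geq h$, and each vertex of $A$ is joined, by a path in $A$ of length
at most $w$, to a vertex at distance exactly $h$ from $E$.
\end{Def}

\begin{Lem}\label{L:thicken}
If $A$ rests on $E$ at height $h$ with reach $w$, and $0<I<h$ is an integer,
then $N_I(A)$ rests on $E$ at height $h-I$ with reach $w+2I$.
\end{Lem}

\begin{proof}
Clearly $d(N_I(A),E)\geq h-I$.  From a vertex of $N_I(A)$ follow a geodesic to
$A$, then a path given by Definition~\ref{D:rests}, and then the first $I$
edges of a geodesic to $E$.
\end{proof}

\begin{Def}\label{D:tower}
Let $0\leq j\leq m$.  A \emph{tower} with $j$ floors and reach $w$ is a sequence
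$Y_0,E_1,Y_1,\ldots,E_j,Y_j$ of subsets of $X$, in which each $Y_i$ is finite,
each $E_i$ is connected, and the following hold for $1\leq i\leq j$.
\begin{enumerate}
\item $E_i\cup Y_i\subset N_{I_i}(Y_{i-1})$.
\item $Y_i$ rests on $E_i$ at height $I_i$ with reach $w$.
\item If $i\geq2$, then $E_i$ rests on $E_{i-1}$ at height $I_{i-1}-I_i$ with
reach $w$.
\end{enumerate}
The sets $E_i$ are the \emph{floors}, and $Y_j$ is the \emph{top}.
\end{Def}

One would like to use the floors as branch sets of a large minor.  The
difficulty is that a path from the top to a low floor may have to cross all
the floors in between.  In Sections~\ref{S:havens} and~\ref{S:top} we use the
floors in a different way, and prove the following.

\begin{Prop}\label{P:top}
There is a constant $c_m$ such that the top of any tower with $m$ floors and
reach $r\geq I_1$ has a $2$-colouring which is $(r,c_mr)$-bounded in $N_J(Y_0)$.
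\end{Prop}

\begin{proof}[Proof of Theorem~\ref{T:colouring}, assuming
Proposition~\ref{P:top}]
We prove by downward induction on $j$ that there is a constant $c_j$ such that
the top of any tower with $j$ floors and reach $r\geq I_1$ has a colouring with
$2^{m+1-j}$ colours which is $(r,c_jr)$-bounded in $N_J(Y_0)$.  The case $j=m$
is Proposition~\ref{P:top}.

Let $j<m$, and put $I=I_{j+1}$ and $D=N_I(Y_j)$.  Then $D\subset N_J(Y_0)$.  The
components of $D$ can be treated separately.  In one of them choose a vertex
$v$, put $f=d_D(v,\cdot)$, and consider the layers
\[
        A_p=\{y\in Y_j:pr\leq f(y)<(p+1)r\}\qquad(p\geq0).
\]
An $r$-chain which uses only layers of one parity stays in a single layer.
So it suffices to colour each layer suitably with $2^{m-j}$ colours, and to use
disjoint sets of colours for the two parities.  If $p\leq5$, then any two
vertices of $A_p$ are joined in $D$ by a path of length at most $12r$, and one
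colour suffices.

Let $p\geq6$ and put $U=\{x\in D:f(x)\leq(p-6)r\}$.  If $j=0$, let $E=U$.
Otherwise $D$ rests on $E_j$ at height $I_j-I$ with reach $3r$, by
Lemma~\ref{L:thicken}.  In this case let $E$ be the union of the paths given by
Definition~\ref{D:rests}, one for each vertex of $U$; then $E$ rests on $E_j$
with the same height and reach.  In both cases $E$ is a connected subset of
$D$ containing $U$, and $f\leq(p-3)r$ on $E$.

Put $A'=A_{p-1}\cup A_p\cup A_{p+1}$.  If $y\in A'$, then $d(y,E)>I$.  Indeed, a
path of length at most $I$ from $y$ lies in $D$, and $f(y)\geq(p-1)r$.  A
geodesic of $D$ from $y$ to $v$ reaches $U$ within $8r$ steps.  Stop it at its
first vertex at distance $I$ from $E$, and let $Y'$ be the union of these paths
over all $y\in A'$.  Then $Y'$ is finite, contains $A'$, and rests on $E$ at
height $I$ with reach $8r$.  Appending $E,Y'$ gives a tower with $j+1$ floors
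and reach $8r$.  Every path in $Y_j$ of length at most $r$ which starts in $A_p$
lies in $A'$.  Hence the colouring of $Y'$ given by induction restricts to a
suitable colouring of $A_p$, and we may take $c_j=\max\{12,8c_{j+1}\}$.

The case $j=0$ proves the theorem for finite $Y$ and $r\geq I_1$, with
$k=2^{m+1}$.  Smaller values of $r$ are covered by enlarging $c$.  Infinite $Y$
are covered by compactness, since a chain violating the conclusion involves
only finitely many vertices and paths.
\end{proof}

\section{Havens}\label{S:havens}

In this section and the next we fix a tower with $m$ floors and reach
$r\geq I_1$.  Put
\[
        Y=Y_m,\qquad G=E_{m+1}=N_{100}(Y).
\]
For $1\leq i\leq t$ put $W_i=N_{3I_1+10(t-i)}(Y_0)$.  Let $\delta_i$ be the path
metric of $W_i$, and let $B_i(Z,\rho)$ be the closed $\rho$-neighbourhood of $Z$
for this metric.  Then
\[
        G\subset W_t\subset\cdots\subset W_1\subset N_J(Y_0),
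        \qquad \delta_1\leq\cdots\leq\delta_t,
\]
and $N_{10}(W_j)\subset W_i$ for $i<j$.

Fix an integer $R\geq10$, to be specified in Section~\ref{S:top}.  The next
definition adapts the havens of Seymour--Thomas \cite{ST}.

\begin{Def}\label{D:haven}
Let $G'\subset G$.  A \emph{haven} of order $M$ in $G'$ assigns to each
$Z\subset G$ with $|Z|\leq M$ a component $\beta(Z)$ of
$G'\setminus B_t(Z,R)$ and a connected set $T(Z)\subset Y\cap\beta(Z)$, so that
\[
        \beta(Z')\subset\beta(Z)
        \quad\text{and}\quad
        T(Z)\cap\beta(Z')\neq\emptyset
        \qquad\text{whenever }Z\subset Z'.
\]
\end{Def}

\begin{Prop}\label{P:dichotomy}
For every $M$ there is $\kappa$, depending only on $t$ and $M$, such that either
$G$ has a haven of order $M$, or $Y$ has a tree-decomposition in which every bag
is covered by $\kappa$ balls of radius $10^tR$ for the metric $\delta_1$.
\end{Prop}

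\begin{proof}
Choose $e$ so large that $\nu=(e+1)M+1$ satisfies $2^e\geq t(2^t\nu)^t$.  Put
\[
        \kappa=2^t\nu,\qquad \nu_i=2^{t-i}\nu,\qquad \rho_i=2\cdot10^{t-i}R
        \qquad(1\leq i\leq t).
\]
Call a set \emph{small} if it is covered by $\kappa$ balls of radius $\rho_1$
for $\delta_1$.  For a connected set $T\subset Y$, let $\partial T$ be its set of
neighbours in $Y\setminus T$.  Call $T$ \emph{good} if $T\cup\partial T$ has a
tree-decomposition with small bags, one of which contains $\partial T$, and
\emph{bad} otherwise.  We have:
\begin{itemize}
\item[$(*)$] If $T$ is bad, $S\subset T$, and $S\cup\partial T$ is small, then
some component of $T\setminus S$ is bad.
\end{itemize}
Indeed, decompositions for all the components could be attached to the bag
$S\cup\partial T$.

If every component of $Y$ is good, the second alternative holds.  So let $T_0$
be a bad component of $Y$.  For $i=1,\ldots,t$ in turn, choose
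$\Sigma_i\subset G$ with $|\Sigma_i|\leq\nu_i$, and a bad component $T_i$ of
$T_{i-1}\setminus B_i(\Sigma_i,\rho_i)$, so that $|T_i|$ is as small as possible.
The choice $\Sigma_i=\emptyset$ is allowed.  For $Z\subset G$ with $|Z|<\nu$, a
\emph{$Z$-cell} is a bad component of $T_t\setminus B_t(Z,R+10)$.  Since
$\nu_1+\cdots+\nu_t+\nu=\kappa$, all the sets to which we apply $(*)$ below are
small.  In particular, each $Z$-cell contains a $Z'$-cell whenever
$Z\subset Z'$ and $|Z'|<\nu$.

\smallskip
\emph{Claim 1.  For each cell $T$ and each $i$, there are a vertex
$x\in T_{i-1}$ adjacent to $T$ and a vertex $z\in\Sigma_i$ such that
$\delta_i(x,z)=\rho_i$, and $\delta_i(x,\Sigma_j)>\rho_i$ for all $j>i$.}

Let $T$ be a $Z$-cell, choose $v\in T$, and put
$\Sigma=\Sigma_{i+1}\cup\cdots\cup\Sigma_t\cup Z\cup\{v\}$.  Then
$|\Sigma|\leq\nu_i$.  By $(*)$, the set $T\setminus B_i(\Sigma,\rho_i)$ has a bad
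component, which is smaller than $T_i$.  By the choice of $T_i$, it is not a
component of $T_{i-1}\setminus B_i(\Sigma,\rho_i)$.  So $T$ has a neighbour
$x\in T_{i-1}\setminus T$ outside $B_i(\Sigma,\rho_i)$.  The vertex $x$ lies in
none of the balls removed in passing from $T_i$ to $T$.  As $x\notin T$, it must
therefore lie in $B_i(z,\rho_i)$ for some $z\in\Sigma_i$.  Since $T$ avoids this
ball, $\delta_i(x,z)=\rho_i$.

\smallskip
\emph{Claim 2.  There are no $2^e$ cells at pairwise distance greater than
$10$.}

Otherwise, since $2^e\geq t\nu_1\cdots\nu_t$, there are $t$ such cells
$T^1,\ldots,T^t$ for which Claim~1 gives the same centres $z_1,\ldots,z_t$.  Let
$x_i^a$ be the corresponding neighbour of $T^a$.  For each $a$ take a
$\delta_i$-geodesic from $x_i^a$ to $z_i$ and delete its first two vertices.  Let
$A_i$ be the union of these $t$ paths.  It is connected.  The function
$\delta_i(z_i,\cdot)$ is at most $\rho_i-2$ on $A_i$ and at least $\rho_i+1$ on
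$T^a$, so $\delta_i(A_i,T^a)=3$.  Paths of length at most $3$ from $Y$ lie in
$W_i$, and hence $d(A_i,T^a)=3$.

Let $i<j$.  Since $x_j^1\in T_{j-1}\subset T_i$, we have
$\delta_i(z_i,z_j)\geq\rho_i-\rho_j$.  If $x\in A_i$ lies $u$ steps along the
geodesic from $x_i^a$, then
\[
        \delta_i(x,z_j)\geq\max\{\rho_i-u,\;u-\rho_j\}
        \geq(\rho_i-\rho_j)/2.
\]
As $A_j\subset B_i(z_j,\rho_j)$, we get
$\delta_i(A_i,A_j)\geq(\rho_i-3\rho_j)/2>10$.  Since $N_{10}(A_j)\subset W_i$, it
follows that $d(A_i,A_j)>10$.  The sets $A_i$ and $T^a$ contradict
Lemma~\ref{L:touch}.

\smallskip
Say that a $Z$-cell with $|Z|\leq eM$ \emph{splits} if, for some $Z'$ with
$|Z'|\leq M$, it contains two $(Z\cup Z')$-cells at distance greater than $10$.
If all such cells split, then splitting the $\emptyset$-cell $T_t$ through $e$
generations contradicts Claim~2.  So some $Z_0$-cell $T$ with $|Z_0|\leq eM$ does
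not split.

Let $|Z|\leq M$.  Any two $(Z_0\cup Z)$-cells in $T$ are joined by a path of
length at most $10$.  Such a path lies in $G$ and avoids $B_t(Z,R)$.  Thus all
these cells lie in one component $\beta(Z)$ of $G\setminus B_t(Z,R)$.  Let $T(Z)$
be any one of them.  If $Z\subset Z'$ and $|Z'|\leq M$, then $T(Z)$ contains a
$(Z_0\cup Z')$-cell, so it meets $\beta(Z')$.  It follows that
$\beta(Z')\subset\beta(Z)$.  This is a haven of order $M$.
\end{proof}

\section{The top of a tower}\label{S:top}

We now show that $G$ has no haven of large order.  Put
\[
        \ell=3mr+20,\qquad R=10\ell,
\]
and for $Q\subset Y$ put $S(Q)=\{x\in G:d_G(x,Q)\leq\ell\}$.

\subsection{Columns}

For $1\leq i\leq m$ the set $E_{i+1}$ rests on $E_i$ at height
$h_i=I_i-I_{i+1}$ with reach $2r$; for $i=m$ this is Lemma~\ref{L:thicken}.
For each $y\in G$ we may therefore choose a walk
\[
        \Gamma(y)=P_{m+1}(y)\,\gamma_m(y)\,P_m(y)\cdots\gamma_1(y)\,P_1(y)
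\]
starting at $y$, as follows.  The path $P_{i+1}(y)$ lies in $E_{i+1}$, has length
at most $2r$, and ends at distance $h_i$ from $E_i$.  The path $\gamma_i(y)$ is a
shortest path from there to $E_i$, and $P_1(y)$ is the last vertex of
$\gamma_1(y)$.  We call $\Gamma(y)$ the \emph{column} of $y$.  Its length is at
most $3mr$.  Put
\[
        \Gamma^+(y)=\Gamma(y)\cup\{x\in G:d_G(x,y)\leq\ell+1\}.
\]

\begin{Lem}\label{L:columns}
Let $y,y'\in G$.
\begin{enumerate}
\item $d(E_i,E_j)>800$ for $1\leq i<j\leq m+1$.
\item $d(\gamma_i(y),E_j)>100$ for $j\notin\{i,i+1\}$.
\item If $j\leq m$, a vertex of $\Gamma(y)$ at distance $a\leq100$ from $E_j$ is
within $a$ of $P_j(y)$.
\item If $Q\subset Y$ and $y\notin S(Q)$, then $d(\Gamma(y),Q)>20$.
\item If $\delta_t(y,y')>R$, then $d(\Gamma^+(y),\Gamma^+(y'))>100$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $\sigma_i=I_i+\cdots+I_{m+1}<\frac{10}9I_i$.  For $j>i$ we have
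$E_j\subset N_{\sigma_{i+1}}(Y_i)$, and so
\begin{equation}\label{E:floors}
        d(E_i,E_j)\geq I_i-\sigma_{i+1}>\tfrac89I_i.
\end{equation}
This gives (1).  If $j<i$, then (2) follows from \eqref{E:floors}, since
$\gamma_i(y)\subset N_{I_i}(E_i)$ and $I_j\geq10I_i$.  Suppose that $j\geq i+2$,
and let $x$ lie $u$ steps along $\gamma_i(y)$.  Then $d(x,E_{i+1})\leq u$ and
$d(x,E_i)=h_i-u$.  Applying \eqref{E:floors} twice gives
\[
        d(x,E_j)\geq\max\{\tfrac89I_{i+1}-u,\;u-\sigma_{i+2}\}
        \geq\tfrac7{18}I_{i+1}>100.
\]

In (3), the vertex lies on $P_j(y)$, $\gamma_j(y)$ or $\gamma_{j-1}(y)$, by (1)
and (2).  The path $\gamma_j(y)$ is a shortest path to $E_j$ and ends in
$P_j(y)$.  The path $\gamma_{j-1}(y)$ starts in $P_j(y)$, and after $u$ steps it
is at least $u$ away from $E_j$, because $d(E_j,E_{j-1})\geq h_{j-1}$.  This
proves (3).

For (4), note that $d(Y,E_m)\geq I_m=h_m+100$, so $d(\gamma_m(y),Y)\geq100$.
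By (1) and (2), only the part $P_{m+1}(y)$ of the column can come within $20$ of
$Q$.  If it does, then $d_G(y,Q)\leq2r+20\leq\ell$.

Finally, $\Gamma^+(y)$ lies in $N_{\sigma_1+I_1}(Y_0)$, so its
$100$-neighbourhood lies in $W_t$.  Also
$\Gamma^+(y)\subset B_t(y,\ell+1)$.  Since $R-2(\ell+1)>100$, (5) follows.
\end{proof}

\subsection{Rerouting through the floors}

Divide the floors into $t^2$ \emph{blocks}: block $b$ consists of the $E_j$
with $(b-1)t<j\leq bt$.  Let $\Gamma^b(y)$ be the initial part of $\Gamma(y)$
which ends with $\gamma_{(b-1)t+1}(y)$.  It meets every floor of block $b$, and
by Lemma~\ref{L:columns} it is more than $100$ away from the floors of all
earlier blocks.  For $\Phi\subset G$ put
\[
        F_j(\Phi)=\bigcup_{\varphi\in\Phi}N_{30}(P_j(\varphi)).
\]

The next lemma replaces a path in $G$, of arbitrary length, by a route which
runs in the floors of one block except near a bounded number of columns.

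\begin{Lem}\label{L:reroute}
Let $\Phi\subset G$ be finite, let $1\leq b\leq t^2$, and let $\pi$ be a path in
$G\setminus B_t(\Phi,R)$ with ends $y,y'$.  There is a set $\Psi$ of at most
$2t|\Phi|^t+2$ vertices of $\pi$, including $y$ and $y'$, such that $y$ and $y'$
are joined by a path in
\[
        \bigcup_{z\in\Psi}N_{10}(\Gamma^b(z))\;\cup
        \bigcup_{(b-1)t<j\leq bt}\bigl(E_j\setminus F_j(\Phi)\bigr).
\]
\end{Lem}

\begin{proof}
Write $F_j=F_j(\Phi)$, and let $j$ range over block $b$.  By
Lemma~\ref{L:columns}(5), the column of each vertex of $\pi$ is more than $70$
away from $F_j$.  Call two vertices $z,z'$ of $\pi$ \emph{linked} if
$d(\Gamma^b(z),\Gamma^b(z'))\leq10$, or if some component of some
$E_j\setminus F_j$ is within $10$ of both $\Gamma^b(z)$ and $\Gamma^b(z')$.
Consecutive vertices of $\pi$ are linked.  Let $\Psi$ be a shortest sequence
from $y$ to $y'$ in which consecutive terms are linked.  It remains to bound its
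length.

If $\Psi$ has more than $2t|\Phi|^t+2$ terms, then taking alternate terms gives
$p=t|\Phi|^t+2$ vertices $z_1,\ldots,z_p$, no two of which are linked.  Write
$\Gamma_a=\Gamma^b(z_a)$.  Fix $a$ and $j$, and take a path in the connected set
$E_j$ from $\Gamma_a$ to one of the other $\Gamma_{a'}$.  Until it meets $F_j$,
this path stays in one component of $E_j\setminus F_j$, and so it stays more
than $10$ away from all $\Gamma_{a'}$ with $a'\neq a$.  Hence it does meet $F_j$.
Stop it at its first vertex in $F_j$, and discard the part before its last
vertex at distance $3$ from $\Gamma_a$.  We obtain a path $\pi_{aj}\subset E_j$
which is at distance exactly $3$ from $\Gamma_a$, is more than $10$ away from the
other $\Gamma_{a'}$, and ends in $N_{30}(P_j(\varphi))$ for some
$\varphi=\varphi(a,j)\in\Phi$.

In particular $\Phi\neq\emptyset$.  By the pigeonhole principle there are $t$
indices $a$ such that, for each $j$, the vertex $\varphi(a,j)=\varphi_j$ is the
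same for all of them.  Let $A_j$ be the union of $N_{30}(P_j(\varphi_j))$ and the
$t$ corresponding paths $\pi_{aj}$.  The sets $A_j$ are connected and lie in
$N_{30}(E_j)$, so they are pairwise more than $10$ apart.  Each is at distance
exactly $3$ from each of the $t$ chosen sets $\Gamma_a$, and these are also
pairwise more than $10$ apart.  This contradicts Lemma~\ref{L:touch}.
\end{proof}

\subsection{Construction of a fat minor}

The branch sets will be subsets of $Y$ which are just large enough to stay in
contact with the haven.

\begin{Lem}\label{L:branch}
Let $\beta$ be a haven of order $2M+1$ in $G'\subset G$.  There are a connected
set $Q\subset Y\cap G'$, a set $Z^*$ with $|Z^*|\leq M+1$, and a haven $\beta'$ of
order $M$ in $G'\setminus S(Q)$, such that for every $Z$ with $|Z|\leq M$, the set
$\beta'(Z)$ contains $\beta(Z^*\cup Z)$ and has a neighbour in $S(Q)$.
\end{Lem}

\begin{proof}
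Call $Q\subset Y$ \emph{robust} if $S(Q)$ meets $\beta(Z)$ for every $Z$ with
$|Z|\leq M$.  The finite connected set $T(\emptyset)$ is robust.  Let $Q$ be a
minimal connected robust subset of it, and choose $v\in Q$ such that
$Q\setminus\{v\}$ is connected or empty.  Then $S(Q\setminus\{v\})$ misses
$\beta(Z')$ for some $Z'$ with $|Z'|\leq M$.  Put $Z^*=Z'\cup\{v\}$.  Since
$S(\{v\})\subset B_t(v,R)$, the set $\beta(Z^*)$ misses $S(Q)$.

For $|Z|\leq M$, let $\beta'(Z)$ be the component of
$G'\setminus(S(Q)\cup B_t(Z,R))$ which contains $\beta(Z^*\cup Z)$, and put
$T'(Z)=T(Z^*\cup Z)$.  This is a haven of order $M$.  The set $\beta'(Z)$ lies in
the connected set $\beta(Z)$, and is a proper subset of it because $\beta(Z)$
meets $S(Q)$.  So $\beta'(Z)$ has a neighbour in $\beta(Z)\setminus\beta'(Z)$.
Any such neighbour lies in $S(Q)$.
\end{proof}

\begin{Prop}\label{P:no-haven}
There is a constant $M$ such that $G$ has no haven of order $M$.
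\end{Prop}

\begin{proof}
Define $\mu_0=0$ and $\mu_b=\mu_{b-1}+2t\mu_{b-1}^t+2$.  Put $\mu=\mu_{t^2}$ and
$M=2^{2t}(\mu+1)-1$, and suppose that $G$ has a haven $\beta_0$ of order $M$.
Apply Lemma~\ref{L:branch} $2t$ times in succession.  We obtain sets $Q_i$, $Z_i$
and havens $\beta_i$, for $1\leq i\leq2t$.  The last haven has order $\mu$ and
lies in the complement of all the sets $S(Q_i)$.  By construction
\begin{equation}\label{E:branch}
        d_G(Q_i,Q_j)>\ell\qquad(i\neq j).
\end{equation}
If $|\Phi|\leq\mu$, then $\beta_{2t}(\Phi)$ contains
$\beta_i(Z_{i+1}\cup\cdots\cup Z_{2t}\cup\Phi)$, so it has a neighbour in $S(Q_i)$
for every $i$.

Label the vertices of $K_{t,t}$ by $1,\ldots,2t$ and its edges by
$1,\ldots,t^2$.  We use the $Q_i$ as branch sets, and construct the branch path
$L_b$ of edge $b$ using block $b$.  Suppose that $L_1,\ldots,L_{b-1}$ have been
constructed, together with a set $\Phi\subset G$ such that $|\Phi|\leq\mu_{b-1}$
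and each $L_a$ lies in the union of the floors of block $a$ and the sets
$N_{10}(\Gamma^+(\varphi))$, $\varphi\in\Phi$.

Let edge $b$ join $i$ to $i'$.  Take a path in $\beta_{2t}(\Phi)$ from a
neighbour $y$ of $S(Q_i)$ to a neighbour $y'$ of $S(Q_{i'})$.  Apply
Lemma~\ref{L:reroute} to it, obtaining a set $\Psi$ and a new path from $y$ to
$y'$.  Add geodesics of $G$ from $y$ to $Q_i$ and from $y'$ to $Q_{i'}$; they have
length $\ell+1$.  Let $L_b$ be a path from $Q_i$ to $Q_{i'}$ in the resulting set.
The induction continues with $\Phi\cup\Psi$ in place of $\Phi$.

It remains to check distances.  A path of length at most $2$ starting in $Y$
lies in $G$, so \eqref{E:branch} shows that the branch sets are at distance at
least $3$ from one another.  Let $p\notin\{i,i'\}$.  The floors are far from
$Q_p$ by Lemma~\ref{L:columns}(1).  For $z\in\Psi$, the set $N_{10}(\Gamma(z))$
is more than $10$ away from $Q_p$, by Lemma~\ref{L:columns}(4).  A vertex $u$
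steps along the geodesic from $y$ to $Q_i$ has $d_G$-distance at least
$\max\{\ell+1-u,u\}>2$ from $Q_p$, by \eqref{E:branch} and since
$y\notin S(Q_p)$.  The same holds for the other geodesic.  Hence
$d(L_b,Q_p)\geq3$.

Now let $a<b$.  Each of $L_a$ and $L_b$ consists of a part in the floors of its
block and a remainder.  The two floor parts are far apart by
Lemma~\ref{L:columns}(1).  The two remainders are more than $80$ apart by
Lemma~\ref{L:columns}(5).  The remainder of $L_b$ lies in $G$ or within $10$ of
the sets $\Gamma^b(z)$, so it is more than $90$ away from the floors of block
$a$.  Finally, suppose that a vertex $x$ of a floor $E_j$ of block $b$ is within
$2$ of the remainder of $L_a$.  As $G$ is far from $E_j$, the vertex $x$ is within
$12$ of a column $\Gamma(\varphi)$ with $\varphi\in\Phi$.  By
Lemma~\ref{L:columns}(3) it is within $24$ of $P_j(\varphi)$.  So
$x\in F_j(\Phi)$, and $x$ is not in the floor part of $L_b$.  Hence
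$d(L_a,L_b)\geq3$, and we have constructed a $3$-fat $K_{t,t}$ minor.
\end{proof}

To finish we use two known results.  Nguyen--Scott--Seymour \cite[1.2]{NSS1}
proved that if a graph has a tree-decomposition in which every bag is a union
of at most $\kappa$ cliques, then it is quasi-isometric to a graph of
tree-width at most $\kappa$, with constants depending only on $\kappa$.  Bonamy
et al.\ \cite{BBE} proved that the class of graphs of tree-width at most
$\kappa$ has asymptotic dimension at most one.  Together these give the
following.

\begin{Thm}[\cite{NSS1,BBE}]\label{T:treewidth}
For every $\kappa$ there is $\Delta$ such that any finite graph with a
tree-decomposition whose bags are unions of at most $\kappa$ cliques has a
$2$-colouring in which the ends of every monochromatic path are at distance at
most $\Delta$.
\end{Thm}

\begin{proof}[Proof of Proposition~\ref{P:top}]
By Propositions~\ref{P:dichotomy} and~\ref{P:no-haven}, $Y$ has a
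tree-decomposition whose bags are covered by a constant number $\kappa$ of
$\delta_1$-balls of radius $\rho=10^tR$.  Note that $\rho$ is at most a constant
multiple of $r$.  Replace each bag by its $r$-neighbourhood in $d_Y$.  The
result is again a tree-decomposition, because $d_Y$-balls are connected.

Let $Y^*$ be the graph on $Y$ in which two vertices are adjacent if they lie in
a common enlarged bag and have $\delta_1$-distance at most $2(\rho+r)$.  The
enlarged bags form a tree-decomposition of $Y^*$, and each is a union of at
most $\kappa$ cliques.  Distinct vertices at $d_Y$-distance at most $r$ are
adjacent in $Y^*$.  So the colouring of $Y^*$ given by
Theorem~\ref{T:treewidth} is $(r,2\Delta(\rho+r))$-bounded in
$W_1\subset N_J(Y_0)$.
\end{proof}

\section{Hubs}\label{S:hubs}

A \emph{pointed set} is a pair $(U,p)$ consisting of a set $U$ and a vertex $p$,
called its \emph{hub}.  The hub need not lie in $U$.  The point of the next
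theorem is that $R_0$ does not depend on $r$.

\begin{Thm}\label{T:hubs}
Put $R_0=J+6$.  For every integer $r\geq1$ there are $n_0$ and $\lambda$,
depending only on $t$ and $r$, and $n_0$ families of pointed sets in $X$, such
that:
\begin{enumerate}
\item the sets in each family are pairwise disjoint;
\item $U\subset N_\lambda(p)$ for each pointed set $(U,p)$;
\item for every path $P$ of length at most $r$ there is a pointed set $(U,p)$
with $P\subset U$ and $d(p,P)\leq R_0$.
\end{enumerate}
\end{Thm}

\begin{proof}
Put $L=(2c+2)r$.  For each $Y\subset X$ take a $k$-colouring which is
$(2r,2cr)$-bounded in $N_J(Y)$.  For each colour $a$, divide the vertices of
that colour into classes, two vertices being equivalent if a monochromatic
$2r$-chain joins them.  Let $\mathcal U_a(Y)$ consist of the $r$-neighbourhoods
of these classes in $d_Y$.  The members of $\mathcal U_a(Y)$ are disjoint and have
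diameter at most $L$ in $N_J(Y)$.  Every path in $Y$ of length at most $r$ lies
in a member of some $\mathcal U_a(Y)$.

We define recursively \emph{admissible} sequences $(U_1,\ldots,U_j)$, each with a
list of colours $(a_1,\ldots,a_j)$, a vertex $v_j$ and sets $F_j$, $Y_j$.  The
empty sequence is admissible, with $Y_0=X$.  An admissible sequence
$(U_1,\ldots,U_{j-1})$ may be extended by any colour $a_j$ and any
$U_j\in\mathcal U_{a_j}(Y_{j-1})$.  For this extension choose $v_j\in U_j$.  For
each $i<j$ we have $v_i,v_j\in U_i$, so we may choose a path $P_{ij}$ from $v_i$ to
$v_j$ of length at most $L$ in $N_J(Y_{i-1})$.  Put
\[
        F_j=\{v_j\}\cup\bigcup_{i<j}P_{ij},
        \qquad
        Y_j=U_j\setminus N_{R_0}(F_j).
\]
If $j<i'$, then $P_{i'j'}\subset N_J(Y_j)$, and therefore
$d(P_{ij},P_{i'j'})>R_0-J=6$.  By Lemma~\ref{L:ramsey}, every admissible sequence
has fewer than $q=q(t,L)$ terms.  In particular $|F_j|\leq q(L+1)$.  Enumerate
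each set $F_j$.

For each non-empty list of colours $(a_1,\ldots,a_j)$ with $j<q$, and each
$u\leq q(L+1)$, we form one family.  It consists of the pairs $(U_j,p)$, where
$(U_1,\ldots,U_j)$ is admissible with this list of colours, and $p$ is the $u$-th
vertex of $F_j$, if there is one.  Two different admissible sequences with the
same list are disjoint at the first term where they differ, which gives (1).
Both $U_j$ and $F_j$ lie in $N_L(v_j)$, which gives (2) with $\lambda=2L$.

Let $P$ be a path of length at most $r$.  It lies in $Y_0$.  If it lies in
$Y_{j-1}$, then it lies in some $U_j$ extending the sequence, and either it
meets $N_{R_0}(F_j)$ or it lies in $Y_j$.  The second alternative cannot occur
$q$ times in succession.  This proves (3).
\end{proof}

\section{Construction of the trees}\label{S:trees}

We return to a geodesic metric space $X_0$ with no $K$-fat $H$ minor, and now
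write $d$ for its metric.  Put
\[
        C=2R_0+1,\qquad r=\lceil2C/\eps\rceil.
\]

\begin{Lem}\label{L:scale}
There are $n_0$ and $\lambda\geq1$, depending only on $t$ and $r$, such that for
every $s\geq K$ there are families
$\mathcal V_1(s),\ldots,\mathcal V_k(s)$ of subsets of $X_0$ and families
$\mathcal H_1(s),\ldots,\mathcal H_{n_0}(s)$ of pointed sets in $X_0$ with the
following properties.
\begin{enumerate}
\item The members of $\mathcal V_a(s)$ have diameter at most $\lambda s$, and
points of distinct members are more than $s$ apart.
\item Any two points at distance at most $rs$ lie in a common member of some
$\mathcal V_a(s)$.
\item The sets in $\mathcal H_b(s)$ are pairwise disjoint, and each lies within
$\lambda s$ of its hub.
\item If $d(x,y)\leq(r+1)s$, then some $\mathcal H_b(s)$ contains a pair $(U,p)$
with $x,y\in U$ and $d(x,p)+d(p,y)\leq d(x,y)+2R_0s$.
\end{enumerate}
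\end{Lem}

\begin{proof}
By Lemma~\ref{L:graph} we may take $X=X_s$.  Apply Theorem~\ref{T:colouring} with
$Y=X$ and $3r$ in place of $r$.  Let $\mathcal V_a(s)$ consist of the
$r$-neighbourhoods in $X_s$ of the classes of vertices joined by $3r$-chains of
colour $a$.  This gives (1) and (2).  Apply Theorem~\ref{T:hubs} with $r+1$ in
place of $r$ to obtain the families $\mathcal H_b(s)$.  If $d(x,y)\leq(r+1)s$,
then subdividing a geodesic from $x$ to $y$ gives a path in $X_s$ of length at
most $r+1$.  So there is a pointed set containing $x$ and $y$ whose hub is within
$R_0s$ of this geodesic, which gives (4).
\end{proof}

Choose an integer $g$ with $2^g\geq16\lambda$.  For each triple $(o,a,b)$ with
$0\leq o<g$, $1\leq a\leq k$ and $1\leq b\leq n_0$ we construct a tree
$T_{o,a,b}$.  Its vertices carry labels in $X_0$, and the length of an edge is
the distance between the labels of its ends.  Put $s_i=2^{o+ig}K$ for $i\geq0$.

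Start with one isolated vertex for each $x\in X_0$, labelled $x$ and identified
with $x$.  The construction proceeds in stages $i=0,1,\ldots$.  Before stage $i$
we have a forest of rooted trees, in which every vertex is at distance at most
$s_i/4$ from its root.

At stage $i$, consider each $V\in\mathcal V_a(s_i)$ together with the trees which
contain a point of $V$.  By Lemma~\ref{L:scale}(1), no tree is considered for
two different sets $V$.  Create a new root, labelled by a point of $V$ chosen
independently of $b$.  For each $(U,p)\in\mathcal H_b(s_i)$ such that $U$ contains
the label of one of the old roots under consideration, create a vertex
labelled $p$.  Join it to the new root and to all those old roots whose labels
lie in $U$.  Join the remaining old roots under consideration directly to the
new root.

The sets $U$ are disjoint, so we again have a forest.  The label of each old
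root is within $\lambda s_i+s_i/4$ of the label of the new root.  Hence every
vertex of the new tree is at distance at most
\[
        s_i/4+\lambda s_i+(2\lambda s_i+s_i/4)\leq4\lambda s_i\leq s_{i+1}/4
\]
from the new root, and the construction can continue.  At every stage, the
partition of $X_0$ into trees and the labels of the roots do not depend on $b$.

Take the union of the forests over all stages.  Join one vertex of each
component to a single new vertex, with any label, and contract the edges of
length zero.  This is the tree $T_{o,a,b}$.  By the triangle inequality, the
natural map $X_0\to T_{o,a,b}$ does not decrease distances.

\begin{proof}[Proof of the Main Theorem]
We have constructed a tree cover of size $n=gkn_0$, which depends only on $H$ and
$\eps$.  The constant $C$ depends only on $H$.

Let $x,y\in X_0$.  Let $j\geq0$ be least such that $d(x,y)\leq r2^jK$, and put
$s=2^jK$.  Write $j=o+ig$ with $0\leq o<g$, so that $s=s_i$.  By
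Lemma~\ref{L:scale}(2), choose $a$ such that $x$ and $y$ lie in a common member
of $\mathcal V_a(s)$.  Let $x',y'$ be the labels of the roots of the trees
containing $x,y$ before stage $i$.  They do not depend on $b$, and
\[
        d(x',y')\leq d(x,y)+s/2\leq(r+1)s.
\]
Choose $b$ and $(U,p)\in\mathcal H_b(s)$ for the pair $x',y'$ by
Lemma~\ref{L:scale}(4).  At stage $i$ both roots are joined to the same vertex
labelled $p$.  So in $T=T_{o,a,b}$,
\[
\begin{aligned}
        d_T(x,y)&\leq s/4+d(x',p)+d(p,y')+s/4\\
        &\leq d(x',y')+2R_0s+s/2
        \leq d(x,y)+Cs.
\end{aligned}
\]
If $j=0$, then $Cs=CK$.  Otherwise $s<2d(x,y)/r$, and $Cs\leq\eps\,d(x,y)$.  Thus
\[
        d_T(x,y)\leq d(x,y)+\max\{CK,\;\eps\,d(x,y)\},
\]
and the cover has distortion $(1+\eps,CK)$.
\end{proof}

\begin{Rem}\label{R:sharp}
The Euclidean plane has no fat $K_5$ minor, but it has no finite tree cover of
distortion $(1,\beta)$.  Suppose that it had one.  Place a large fixed number of
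equally spaced points on a circle, and colour each pair by a tree which
approximates its distance to within $\beta$.  By Ramsey's theorem, one tree does
this for all six distances among some four points.  Consider the three sums
obtained by dividing these points into two pairs and adding the two distances.
In a tree the two largest sums are equal, so in the plane they differ by at
most $2\beta$.  But in a convex quadrilateral the sum of the diagonals is
strictly larger than the other two sums, and the gap grows in proportion to
the radius of the circle.  For a large circle this is a contradiction.
\end{Rem}

\end{document}
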